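\documentclass{amsart}

\usepackage{amssymb,amsfonts,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\A{\mathbb{A}}
\def\F{\mathbb{F}}
\def\bP{\mathbb{P}}
\def\cO{\mathcal{O}}
\def\cG{\mathcal{G}}
\def\cU{\mathcal{U}}
\def\fb{\mathfrak{b}}
\def\d{\mathrm{d}}
\def\eps{\varepsilon}
\def\dist{\mathrm{dist}}

\begin{document}

\pagestyle{plain}

\title{Manin's conjecture for Fano blow-ups of a quadric threefold along a curve of degree three or four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The conjecture of Manin, with the constant of Peyre, is proved over $\Q$ for all smooth Fano threefolds of Picard rank two in the Mori--Mukai families 2-21, 2-23 and 2-26.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

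Manin's conjecture \cite{FMT,Peyre} predicts the number of rational points of bounded anticanonical height on a Fano variety.
For smooth threefolds, most of the known cases depend on a group acting with a dense orbit.
We prove the conjecture over $\Q$ for the blow-up of a smooth quadric threefold along a rational normal quartic, an elliptic quartic, or a twisted cubic (Theorem \ref{main}).
A general member of each of the first two families has a finite automorphism group \cite{CPS}, and none of these threefolds has a conic bundle or a del Pezzo fibration.
To our knowledge, no asymptotic formula was known for any of them.

The problem is to count points of height $H$ on the quadric that lie on the curve modulo $k$, for all $k$ up to $H$.
We regard them as isotropic vectors of length $H/k$ in Kneser neighbours \cite{Kneser} of a fixed lattice.
The main task is to show that few of these neighbours are badly distorted, even when $k$ is as large as $H$.
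For this we pass a line of small height through each point, as Heath-Brown does with planes in \cite{HB}.
This leads to a divisor sum over the space of lines.
We treat it by the hyperbola method and lattices, in the spirit of Daniel \cite{Daniel}, and obtain an inequality that bounds the sum in terms of a smaller power of itself.
For the rational normal quartic, the range $k>H$ is handled by the second extremal contraction.
A similar division between two contractions is made in \cite{BH1}.

The closest earlier results are those of Chambert-Loir and Tschinkel \cite{CT} on blow-ups of projective space along a subvariety of a hyperplane, and of Bonolis, Browning and Huang \cite{BBH} on certain quadric bundle threefolds.
See \cite{BT,BBDG,TTT} for varieties with a dense orbit, \cite{Manin,Tanimoto} for lower and upper bounds on Fano threefolds, and \cite{BH2} for upper bounds on points of a quadric that reduce to a given subvariety.

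\section{Main result}\label{result}

Let $q$ be a non-degenerate isotropic quadratic form on $\Q^5$, with bilinear form $(x,y)=q(x+y)-q(x)-q(y)$, and let $Q\subset\bP^4$ be the associated quadric.
Let $C\subset Q$ be a smooth geometrically connected curve of degree $d\in\{3,4\}$ which is cut out, as a scheme, by quadratic forms $f_1,\dots,f_s$ over $\Q$.
We do not assume that $C$ has a rational point.

We write $\pi:X\to Q$ for the blow-up along $C$, $E$ for its exceptional divisor, and $h$ for the pull-back of the hyperplane class.
Then $-K_X=3h-E$.
By \cite{MM}, $X$ is a Fano threefold, and its effective cone is spanned by $E$ and a second prime divisor $D$, as follows.
\[
\begin{array}{l|c|c|c}
\qquad C & \text{family} & D & \alpha(X)\\ \hline
\text{rational normal quartic} & \text{2-21} & 3h-2E & 1/3\\
\text{elliptic quartic} & \text{2-23} & h-E & 1/6\\
\text{twisted cubic} & \text{2-26} & h-E & 1/6
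\end{array}
\]
Here $\alpha(X)$ is Peyre's effective cone constant.
In the last two cases, $\pi(D)$ is the hyperplane section containing $C$.
In the first case, $|2h-E|$ defines a morphism $X\to Q'$ onto a smooth quadric.
This morphism is again the blow-up of a rational normal quartic, and its exceptional divisor is $D$.
We set
\[
U=X\setminus(E\cup D)
\]
and identify $X\setminus E$ with $Q\setminus C$.

Let $\A$ be the adele ring of $\Q$.
An adelic metric on $-K_X$ determines a height $H_X$, local measures $\omega_{X,v}$, and the Tamagawa measure
\[
\tau_X=\omega_{X,\infty}\prod_p(1-p^{-1})^2\,\omega_{X,p}
\]
on $X(\A)$ (see \cite{Peyre}).
Since $X$ is rational over $\Q$, its Brauer group plays no role.

\begin{thm}\label{main}
For every adelic metric on $-K_X$ and every continuous function $\phi$ on $X(\A)$, we have
\[
\lim_{B\to\infty}\frac{1}{B\log B}\sum_{x\in U(\Q),\ H_X(x)\le B}\phi(x)=\alpha(X)\int_{X(\A)}\phi\,\d\tau_X .
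\]
In particular,
\[
\#\{x\in U(\Q)\mid H_X(x)\le B\}\sim\alpha(X)\,\tau_X(X(\A))\,B\log B .
\]
\end{thm}

The theorem is proved in Section \ref{proof}.

\begin{rem}\normalfont
Only a closed subset is removed, so the conjecture holds in its original form.
This agrees with Gao's theorem \cite{Gao}, by which the geometric exceptional set of $X$ is not Zariski dense.
\end{rem}

\begin{rem}\normalfont
Every member of the three families over $\Q$ with a rational point and Picard rank two is one of our $X$.
The condition on the rank is automatic for 2-23 and 2-26.
It excludes the forms of 2-21 on which the Galois group interchanges the two contractions.
We do not treat those forms, and we obtain no explicit error term.
\end{rem}

\section{The quadric and its twisted heights}\label{twist}

We may assume that $q=x_0x_4-q_0(x_1,x_2,x_3)$.
Fix a finite set of places $S_0\ni 2,\infty$, so large that the geometric data below have good reduction outside $S_0$.
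Implied constants may depend on $Q$, $C$ and $\eps>0$.
In relations between local norms, $\ll$ and $\asymp$ mean $\le$ and $=$ at all $v\notin S_0$.
Such relations can therefore be multiplied over all places.

Let $\|\cdot\|_v$ be the maximum norm.
For points of $Q$ we put
\[
\dist_v(x,y)=\frac{\|x\wedge y\|_v}{\|x\|_v\|y\|_v},\qquad
\delta_v(x)=\min\Big(1,\ \max_i\frac{|f_i(x)|_v}{\|x\|_v^2}\Big).
\]
The identity $(x,y)=-q(x-y)$ shows that
\begin{equation}\label{pair}
|(x,y)|_v\ll\dist_v(x,y)^2\,\|x\|_v\|y\|_v .
\end{equation}
We metrize $-K_Q=\cO(3)$ by these norms, and $\cO(E)$ so that its canonical section has norm $\delta_v$.
For the resulting metric on $-K_X$, we have off $E$
\[
H_X=H^3/e,\qquad \omega_{X,v}=\delta_v^{-1}\omega_{Q,v},
\]
where $H(x)=\prod_v\|x\|_v$ and $e(x)=\prod_v\delta_v(x)^{-1}$.
The point $f(x)=(f_1(x):\dots:f_s(x))$ has height $\asymp H(x)^2/e(x)$.
We put $\tau_Q=\omega_{Q,\infty}\prod_p(1-p^{-1})\omega_{Q,p}$.

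We say that we are in the \emph{cone case} if $C\subset w^\perp$ for a point $w\in Q(\Q)$.
For $p\notin S_0$ and $x\in Q(\F_p)$, the hyperplane $x^\perp$ contains at most $d$ points of $C(\F_p)$, unless we are in the cone case and $x\equiv w$.

Next we introduce adelic balls centred on $C$.
Let $\Gamma_p=\{1,p,p^2,\dots\}$ and $\Gamma_\infty=\Gamma_2$.
A \emph{ball} $\fb$ consists of numbers $k_v\in\Gamma_v$, almost all equal to $1$, and a centre $\ell_v\in C(\Q_v)$ for each $v$ with $k_v>1$.
For $p\notin S_0$ we take $\ell_p$ from a fixed set of representatives of $C(\Z/k_p)$.
The norm of $\fb$ is $|\fb|=\prod_vk_v$.

For $v\in S_0$, fix a smooth positive measure $\mu_v$ on $C(\Q_v)$.
We define a measure $\nu$ on the set of balls by counting the $k_v$ and the $\ell_p$ with $p\notin S_0$, and by using $k_v\mu_v$ for the centres $\ell_v$ with $v\in S_0$.
Since $\#C(\Z/p^j)=p^j(1+O(p^{-1/2}))$, we have, uniformly in $v$ and $M\ge1$,
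\begin{equation}\label{mass}
\nu\{|\fb|\le K,\ k_v\ge M\}\ll K^2/M .
\end{equation}

The ball \emph{contains $x$ at $v$} if $k_v=1$ or $\dist_v(x,\ell_v)\le1/k_v$.
For $x\notin C$, let $k_v(x)$ be the largest $k\in\Gamma_v$ such that $k=1$ or $\dist_v(x,C(\Q_v))\le c_v/k$.
Here $c_v$ is a small constant for $v\in S_0$, and $c_v=1$ otherwise.
As $C$ is smooth, $k_v(x)\asymp\delta_v(x)^{-1}$.
We call $\fb$ \emph{adapted to $x$ at $v$} if it contains $x$ at $v$ and $k_v=k_v(x)$.
When no place is named, the condition is meant at all places.
The balls adapted to $x$ have norm $\asymp e(x)$ and total measure $\asymp1$.

Let $G=\mathrm{SO}(q)$.
For $k\in\Gamma_v$ and $\ell\in Q(\Q_v)$ we set
\[
g_v(k,\ell)=\mathrm{diag}(t,1,1,1,t^{-1})\,\kappa_\ell,\qquad |t|_v=1/k,
\]
where $\kappa_\ell$ moves $\ell$ to $(1:0:0:0:0)$.
We choose $\kappa_\ell$ measurably in a compact subset of $G(\Q_v)$, which is $G(\Z_p)$ for $p\notin S_0$.
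Then
\begin{equation}\label{norm}
\frac{\|g_v(k,\ell)x\|_v}{\|x\|_v}\asymp\max\Big(\frac1k,\ \dist_v(x,\ell),\ \frac{k\,|(x,\ell)|_v}{\|x\|_v\|\ell\|_v}\Big).
\end{equation}
A ball $\fb$ is regarded as the element of $G(\A)$ with components $g_v(k_v,\ell_v)$ if $k_v>1$, and $1$ otherwise.
For $g\in G(\A)$ we define
\begin{gather*}
H_g(x)=\prod_v\|g_vx\|_v,\qquad m(g)=\min_{x\in Q(\Q)}H_g(x),\\
N(g,R)=\#\{x\in Q(\Q)\mid H_g(x)\le R\}.
\end{gather*}
It follows from \eqref{pair} and \eqref{norm} that
\begin{equation}\label{shrink}
H_\fb(x)\asymp H(x)/|\fb|\qquad\text{if $\fb$ contains $x$},
\end{equation}
with equality if $k_v=1$ for all $v\in S_0$.
By \eqref{pair} and the product formula,
\begin{equation}\label{sep}
H_g(x)H_g(y)\,\dist_\infty(g_\infty x,g_\infty y)^2\gg1\qquad\text{if }(x,y)\ne0 .
\end{equation}

We call $Q$ \emph{split} if it contains a line over $\Q$.
In that case $Q$ is the variety of Lagrangian planes $W_x$ in a symplectic space $W=\Q^4$, and $G=\mathrm{PGSp}(W)$.
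The lines on $Q$ are $\Lambda_u=\{x\mid u\subset W_x\}$, with $u\in\bP(W)$.
If $\tilde g$ is a lift of $g\in G(\A)$ with similitude factor $\chi$, we set
\[
H_g(u)=|\chi|^{-1/2}\prod_v\|\tilde g_vu\|_v,\qquad H(u)=\prod_v\|u\|_v .
\]
Thus $H_g(u)$ is the length of a primitive vector on $u$ in a unimodular symplectic lattice $M_g\subset\R^4$, and $H_g(x)$ is comparable with the covolume of $W_x\cap M_g$.
Since $M_g$ is self-dual, its successive minima satisfy $\lambda_1\lambda_4\asymp\lambda_2\lambda_3\asymp1$.
Hence
\begin{equation}\label{minima}
\#\{u\mid H_g(u)\le r\}\ll\frac{r}{\lambda_1}+\frac{r^2}{\lambda_1\lambda_2}+\frac{r^3}{\lambda_1}+r^4 .
\end{equation}
By Minkowski's theorem, each $x\in Q(\Q)$ lies on a rational line $\Lambda_u$ with $H_g(u)\ll H_g(x)^{1/2}$.
The points of $\Lambda_u(\Q)$ correspond to the primitive vectors of the plane lattice $u\wedge(u^\perp\cap M_g)$, whose covolume is $\asymp H_g(u)^2$.
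Therefore
\begin{equation}\label{line}
\#\{x\in\Lambda_u(\Q)\mid H_g(x)\le R\}\ll1+R^2/H_g(u)^2 .
\end{equation}
We put $\lambda(g)=\min(1,\lambda_1)$ and $\Psi(g)=\lambda(g)^{-2}\log(2/\lambda(g))$.
If $Q$ is not split, we put $\Psi=1$.

\begin{lem}\label{point}
For $g\in G(\A)$ and $R\gg1$, we have $N(g,R)\ll R^3+R^{5/2}\Psi(g)$.
\end{lem}
\begin{proof}
If $Q$ is not split, distinct rational points are never orthogonal.
By \eqref{sep}, the points $g_\infty x$ in question are at distance $\gg1/R$ from each other in the compact threefold $Q(\R)$.
So there are $O(R^3)$ of them.

If $Q$ is split, we sum \eqref{line} over the $u$ with $H_g(u)\ll R^{1/2}$.
By \eqref{minima}, there are $O(r^4+r^2\lambda^{-2})$ such $u$ of height at most $r$.
Dyadic summation gives $O(R^3+R^2\lambda^{-2}\log(2R/\lambda))$.
\end{proof}

\section{Proof of the main result}\label{proof}

We use three lemmas whose proofs are postponed to Section \ref{lemmas}.
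The first is an upper bound that remains useful when $e(x)$ is as large as $H(x)$.

\begin{lem}\label{upper}
For $K,R\ge1$, the number of $x\in U(\Q)$ with $K\le e(x)<2K$ and $H(x)\le KR$ is
\[
\ll K^2R^3+K^2R^{5/2}(\log2K)^{4/5}.
\]
\end{lem}

Suppose that $H_X(x)\le B$ and $K\asymp e(x)\ll H(x)$.
Then $K\ll B^{1/2}$, and $H(x)\le KR$ with $R\asymp(B/K^2)^{1/3}$.
Summing over powers of two $K$, we find $O(B\log B)$ such points in $U(\Q)$.
In the same way, for $0<\eta<1/2$,
\begin{multline}\label{strip}
\#\{x\in U(\Q)\mid H_X(x)\le B,\ B^{1/2-\eta}<e(x)\le H(x)\}\\
\ll\eta B\log B+B(\log B)^{4/5}.
\end{multline}
Taking $R\asymp1$, we see that only $O(B(\log B)^{4/5})$ of the points have $e\asymp H$.

If $D\sim h-E$, then $e\ll H$ on $U(\Q)$.
If $D\sim3h-2E$, then the heights attached to $X\to Q'$ are $H'\asymp H^2/e$ and $e'\asymp H^3/e^2$, so that $e'/H'\asymp H/e$.
Apart from points with $e\asymp H$, the set $U(\Q)$ is then the disjoint union of $\{e\le H\}$ and $\{e'\le H'\}$.
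In all cases we conclude that
\begin{equation}\label{apriori}
\#\{x\in U(\Q)\mid H_X(x)\le B\}\ll B\log2B .
\end{equation}
Moreover, it suffices to prove the weak convergence
\begin{equation}\label{half}
\mu_B:=\frac1{B\log B}\sum_{\substack{x\in U(\Q),\ e(x)\le H(x)\\ H_X(x)\le B}}[x]\ \longrightarrow\ \frac16\,\tau_X,
\end{equation}
where $[x]$ is the Dirac measure at $x$.
Indeed, such a statement for a fixed set of rational points passes from one adelic metric to any other.
One cuts $X(\A)$ into pieces on which the ratio of the heights is nearly constant (cf.\ \cite[\S3]{Peyre}).
For the family 2-21, one then adds the statements for $Q$ and $Q'$.

Let $z$ be large, $S=\{\infty\}\cup\{p\le z\}\supset S_0$, and $e_S=\prod_{v\in S}\delta_v^{-1}$.
Implied constants do not depend on $z$ unless this is indicated.
A ball is called \emph{simple} if $k_v=1$ for $v\in S$ and $k_p\le p$ for $p\notin S$.
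A \emph{test function} is a function $\phi:\prod_{v\in S}X(\Q_v)\to[0,1]$ which is Lipschitz at $\infty$, locally constant at the primes, and supported away from $E$ at each $v\in S$.

\begin{lem}\label{cusp}
For $K,Z\ge1$ we have $\int_{|\fb|\le K}\Psi\,\d\nu\ll K^{2+\eps}$.
The number of simple balls with $|\fb|\le K$ and $m(\fb)<1/Z$ is $O(K^{2+\eps}/Z)$.
\end{lem}

\begin{lem}\label{count}
There are $c_0,\theta>0$ with the following property.
If $\phi$ is a test function, $T,Z\ge1$, and $\fb$ is simple with $m(\fb)\ge1/Z$, then
\[
\sum_{\substack{x\in Q(\Q)\setminus C\\ H_\fb(x)^3\le Te_S(x)}}\phi(x)=\frac T3\int\phi\,e_S\,\d\tau_Q+O_{z,\phi}(Z^{c_0}T^{1-\theta}).
\]
\end{lem}

This sum also counts points to which $\fb$ is not adapted.
The next lemma shows that they are rare.

\begin{lem}\label{sieve}
Let $K,R\ge1$.
Consider the pairs $(\fb,x)$ with $x\in U(\Q)$, $|\fb|\le K$, $H_\fb(x)\le R$, and $k_p\le p$ for all $p>z$, such that $\fb$ is adapted to $x$ at all places of $S$ but not at all places.
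Their measure is
\[
\ll K^2R^3/z+(KR)^\eps K^2R^{5/2}.
\]
\end{lem}
\begin{proof}
Put $I(K,R)=\int_{|\fb|\le K}(R^3+R^{5/2}\Psi)\,\d\nu$.
By Lemma \ref{cusp}, $I(K,R)\ll K^2R^3+K^{2+\eps}R^{5/2}$.

First suppose that $\fb$ fails to contain $x$ at some $p>z$.
Let $\fb'$ be obtained from $\fb$ by deleting the component at $p$.
If $(x,\ell_p)\not\equiv0$ modulo $p$, then $H_{\fb'}(x)\le R/p$ by \eqref{norm}, and there are $O(p)$ choices for $\ell_p$.
Otherwise $H_{\fb'}(x)\le R$, and there are at most $d$ choices for $\ell_p$, unless we are in the cone case and $x\equiv w$.
Leaving this last case aside, Lemma \ref{point} gives the acceptable bound
\[
\sum_{z<p\le K}\big(p\,I(K/p,1+R/p)+I(K/p,R)\big).
\]

In the cone case with $x\equiv w$, let $g$ be $\fb'$ with the component $g_p(p,w)$ inserted.
Then $H_g(x)\le R/p$.
Since $w$ is orthogonal to all centres, \eqref{norm} gives $H_g(w)\ll1/p$.
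We have $(x,w)\ne0$ because $x\in U$, so \eqref{sep} yields $p^2\ll R$.
Inserting $g_p(p,w)$ changes $\lambda$ by a factor at most $p^{1/2}$, whence $\Psi(g)\ll p^{3/2}\Psi(\fb')$.
Thus
\[
p\,N(g,R/p)\ll R^3+R^{5/2}\Psi(\fb'),
\]
and the contribution of $p$ is again $O(I(K/p,R))$.

Now suppose that $\fb$ contains $x$.
Then $k_p(x)>k_p$ for some $p>z$.
Let $\fb'$ be the ball containing $x$ that is obtained on replacing $k_p$ by $pk_p$.
It has $|\fb'|\le Kp$ and $H_{\fb'}(x)\le R/p$, and together with $p$ it determines $\fb$.
By \eqref{mass} and Lemma \ref{point}, the primes $p\le R$ contribute
\[
\ll\sum_{p>z}K^2p\,(R/p)^3+\sum_{P=2^j\le R}(R/P)^{5/2}\log(2KP)\int_{|\fb'|\le2KP}\Psi\,\d\nu,
\]
which is acceptable.
If $p>R$, then $H(x)\ll|\fb|R$ and $e(x)\gg|\fb|R$, so $H_X(x)\ll(KR)^2$.
By \eqref{apriori} there are $O((KR)^{2+\eps})$ such $x$.
The balls containing any one of them have measure $O((KR)^\eps)$, by the divisor bound and $e\ll H^2$.
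\end{proof}

We can now prove \eqref{half}.
Fix $\eta$, $z$ and a test function $\phi$, and put $Z=B^{\eta\theta/c_0}$.
Let $\cG$ be the set of simple balls with $|\fb|\le B^{1/2-\eta}$ and $m(\fb)\ge1/Z$.
We define a modified counting function
\[
\tilde N(B)=\sum_{\fb\in\cG}\ \sum_{\substack{x\in Q(\Q)\setminus C\\ |\fb|^2H_\fb(x)^3\le Be_S(x)}}\phi(x).
\]
We apply Lemma \ref{count} with $T=B/|\fb|^2\ge B^{2\eta}$.
The error terms add up to $o(B)$.
By Lemma \ref{cusp}, the condition on $m(\fb)$ changes $\sum|\fb|^{-2}$ by $o(1)$, so that
\[
\sum_{\fb\in\cG}\frac1{|\fb|^2}\sim\Big(\frac12-\eta\Big)\log B\ \prod_{p\le z}\Big(1-\frac1p\Big)\prod_{p>z}\Big(1-\frac1p\Big)\Big(1+\frac{\#C(\F_p)}{p^2}\Big).
\]
The factors at $p>z$ in this product, in $\tau_Q$ and in $\tau_X$ are all $1+O(p^{-3/2})$.
Since $\omega_{X,v}=\delta_v^{-1}\omega_{Q,v}$, we obtain
\begin{equation}\label{model}
\lim_{B\to\infty}\frac{\tilde N(B)}{B\log B}=\frac16\int\phi\,\d\tau_X+O(\eta+z^{-1/2}),
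\end{equation}
with an implied constant independent of $\phi$.

To compare $\tilde N(B)$ with $\mu_B(\phi)$, we need one more bound.
Let $\mathcal A$ be a set of balls with $\nu\{\fb\in\mathcal A,\ |\fb|\le K\}\le\xi K^2$ for all $K\le B$.
Consider the points with $H_X(x)\le B$ and $e(x)\le B^{1/2-\eta}$ whose adapted balls all lie in $\mathcal A$.
By \eqref{shrink} and Lemmas \ref{point} and \ref{cusp}, their number is
\begin{equation}\label{rare}
\ll\sum_{K=2^j\ll B^{1/2-\eta}}\big(\xi K^2R^3+K^{2+\eps}R^{5/2}\big)\ll\xi B\log B+o(B),
\end{equation}
where $R=(B/K^2)^{1/3}$.

For $x\notin C$, let $\fb(x)$ be the unique ball that is trivial on $S$ and adapted to $x$ elsewhere.
For $\fb=\fb(x)$, the inequality in the definition of $\tilde N(B)$ says exactly that $H_X(x)\le B$.
Hence the sum $B\log B\cdot\mu_B(\phi)$ and the part of $\tilde N(B)$ with $x\in U$ differ only in terms of three kinds.
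\begin{enumerate}
\item Points counted by $\mu_B$ with $\fb(x)\notin\cG$.
Either $e(x)>B^{1/2-\eta}$, or $k_p(x)\ge p^2$ for some $p>z$, or $\fb(x)$ is simple with $m(\fb(x))<1/Z$.
In the first case we use \eqref{strip}.
In the other two we use \eqref{rare}, with $\xi\ll1/z$ by \eqref{mass} and $\xi\ll_zB^\eps/Z$ by Lemma \ref{cusp}, respectively.
The total is $\ll(\eta+z^{-1}+o(1))B\log B$.
\item Terms of $\tilde N(B)$ with $\fb=\fb(x)$ and $e(x)>H(x)$.
Here $H_X(x)<e(x)^2\ll_\phi B^{1-2\eta}$, so \eqref{apriori} gives $o(B)$.
\item Terms of $\tilde N(B)$ with $\fb\ne\fb(x)$.
We extend $\fb$ by components adapted to $x$ on $S$.
The resulting balls $\fb'$ have measure $\asymp1$ and satisfy $|\fb'|^2H_{\fb'}(x)^3\ll B$ and $|\fb'|\ll_\phi B^{1/2-\eta}$.
Lemma \ref{sieve} and dyadic summation give $\ll z^{-1}B\log B+o(B)$.
\end{enumerate}

By \eqref{apriori}, the measures $\mu_B$ have bounded mass.
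Let $\mu$ be a weak limit point.
We have shown that
\[
\mu(\phi)\le\tfrac16\tau_X(\phi)+O(\eta+z^{-1/2})
\]
for every test function.
The same holds with equality if $\phi$ is also supported away from $D(\R)$, since then only points of $U$ occur in $\tilde N(B)$.
By \eqref{mass}, \eqref{strip} and \eqref{rare}, we have $\mu\{\delta_v<1/M\}\ll\eta+1/M$ for all $\eta$ and $M$.
Thus $\mu$ gives no mass to $E$ at any place, and $\tau_X$ gives none to $E\cup D$.
The support conditions can therefore be removed by monotone convergence.
Letting $\eta\to0$ and $z\to\infty$, we get $\mu=\frac16\tau_X$.
This proves \eqref{half} and Theorem \ref{main}.

\section{Proofs of three lemmas}\label{lemmas}

In the first two subsections, $Q$ is assumed to be split.

\subsection{Lines meeting the curve}

Let $\Sigma=\{(\ell,u)\in C\times\bP(W)\mid u\subset W_\ell\}$.
This is a $\bP^1$-bundle over $C$.
Its fibre over $u$ is the scheme $C\cap\Lambda_u$, which has length at most two because $C$ is cut out by quadrics.
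The Fitting ideal of the direct image of $\cO_\Sigma$ on $\bP(W)$ is generated by a form $F$ of degree $d$.
We call $u$ \emph{special} if $F(u)=0$, that is, if $\Lambda_u$ meets $C$.

\begin{lem}\label{special}
{\rm(i)} There are $O(T^2)$ rational special $u$ with $H(u)\le T$.

{\rm(ii)} Let $Y,R\ge1$.
There are $O(Y^2\log2R)$ points $x\in U(\Q)$ with $H(x)\le\min(Y,Re(x))$ that lie on a rational special line $\Lambda_u$ with $H(u)\ll Y^{1/2}$.
\end{lem}
\begin{proof}
The surface $\pi(D)$ is not a plane, so its lines are parametrized by a curve.
They contribute $O(T^2)$ to (i) and nothing to (ii).
A line meeting $C$ in length two has a strict transform of negative degree on $D$, so it lies in $\pi(D)$.
Thus every other rational special line meets $C$ in one reduced point $\ell\in C(\Q)$.
Let $\cU_\ell$ be the set of these $u$, and let $t_\ell\in[1,\infty]$ be the infimum of their heights.
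We claim that
\begin{equation}\label{fibre}
\#\{u\in\cU_\ell\mid H(u)\le T\}\ll1+\frac{T^2}{H(\ell)},\qquad\sum_{\ell\in C(\Q)}\Big(\frac1{t_\ell^2}+\frac1{H(\ell)^{3/4}}\Big)<\infty .
\end{equation}
The first bound counts primitive vectors in $W_\ell\cap\Z^4$.
If $C$ has genus one, the finiteness of $\Sigma\to\bP(W)$ gives $t_\ell\gg H(\ell)^c$ with $c>0$.
The convergence then follows from the Mordell--Weil theorem.

Suppose that $C\cong\bP^1$, and let $H_0$ be the standard height on $\bP^1$.
The bundle $(W_\ell)_\ell$ is $\cO(-a)\oplus\cO(-b)$ with $1\le a\le b$ and $a+b=d$.
We have $H(u)\gg H_0(\ell)^b$, unless $u$ is the fibre of $\cO(-a)$, in which case $H(u)\asymp H_0(\ell)^a$.
If $a=1$, these last $u$ form a line in $\bP(W)$.
The corresponding $\Lambda_u$ sweep out a hyperplane section containing $C$, which must be $\pi(D)$.
Hence always $t_\ell\gg H_0(\ell)^2$, while $H(\ell)\gg H_0(\ell)^3$.
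This proves \eqref{fibre}, and (i) follows on summing over the $\ell$ with $t_\ell\le T$.

For $u\in\cU_\ell$, the map $f$ takes $\Lambda_u$ isomorphically onto a line in $\bP^{s-1}$.
Let $J(u)$ be the Pl\"ucker height of that line.
Since $f(x)$ has height $O(YR)$, the line $\Lambda_u$ contributes
\begin{equation}\label{two}
\ll1+Y^2\min\big(H(u)^{-2},\ R^2J(u)^{-1}\big)
\end{equation}
points to (ii).
If $\cU_\ell\ne\emptyset$, then $C\not\subset\ell^\perp$, and the strict transform of the cone $Q\cap\ell^\perp$ has class $h$.
The map $u\mapsto f(\Lambda_u)$ from $\bP(W_\ell)$ to the Grassmannian therefore has degree
\[
(2h-E)^2\cdot h=8-d\ge4 .
\]
In a reduced basis of $W_\ell\cap\Z^4$, it is given by binary forms of bounded degree and of height $O(H(\ell)^{O(1)})$.
This remains true after their common factor is removed.
Elimination then gives $J(u)\gg H(u)^4H(\ell)^{-c}$ for a constant $c$.

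We sum \eqref{two} over $u$.
The terms $1$ give $O(Y)$ by (i).
In the minimum, we take the first entry if $H(u)\le RH(\ell)^{c+1}$, and the second otherwise.
By \eqref{fibre}, the sum of the minima is
\[
\ll\sum_\ell\Big(\frac1{t_\ell^2}+\frac{\log(2RH(\ell))}{H(\ell)}\Big)\ll\log2R .\qedhere
\]
\end{proof}

\subsection{A divisor sum}

We regard $\ell\in Q$ as a bivector and put
\[
\sigma_v(u,\ell)=\frac{\|u\wedge\ell\|_v}{\|u\|_v\|\ell\|_v}.
\]
Since $\mathrm{diag}(t,1,1,1,t^{-1})$ lifts to $\mathrm{diag}(t,t,1,1)$, we have
\begin{equation}\label{unorm}
H_\fb(u)\asymp H(u)\prod_{k_v>1}k_v^{1/2}\max\big(1/k_v,\ \sigma_v(u,\ell_v)\big).
\end{equation}
We say that $\fb$ \emph{meets} $u$ if $\sigma_v(u,\ell_v)\le1/k_v$ whenever $k_v>1$.
Let $\rho(u,K)$ be the measure of the balls of norm at most $K$ that meet $u$.
It is the sum of the products $\prod_v\rho_v(k_v)$ over $\prod_vk_v\le K$.
Here $\rho_v(1)=1$, and for $k>1$ the number $\rho_v(k)$ is the measure of the admissible centres.

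\begin{lem}\label{hyperbola}
For every rational $u$, we have $\rho(u,K)\ll K\log2K$.
There is a constant $c_1$ such that $\rho(u,\infty)\ll\rho(u,c_1H(u)^2)$ whenever $u$ is not special.
\end{lem}
\begin{proof}
The surface $\Sigma$ is locally defined by two equations.
Let $t$ be a local parameter on $C$.
By Weierstrass preparation and division, the equations can be taken to be
\begin{equation}\label{normal}
(t+a_0,\ b_0)\qquad\text{or}\qquad(t^2+a_1t+a_0,\ b_1t+b_0),
\end{equation}
according as the point has length one or two in its fibre.
The coefficients are functions of $u$, and the resultants are $b_0$ and $b_0^2-a_1b_0b_1+a_0b_1^2$.
By its definition, $F$ is divisible by the product of the resultants at the points of a fibre.

Let $p\notin S_0$ and let $u$ be primitive.
Each $\F_p$-point of the fibre gives a pair \eqref{normal} with $a_i,b_i\in p\Z_p$.
For $j\ge1$, the number $\rho_p(p^j)$ counts the common roots of these pairs modulo $p^j$.
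If the fibre is reduced, then $\rho_p(p^j)\le2$.
Otherwise $\rho_p(p)=1$, $\rho_p(p^2)\le p$, and $\rho_p(p^j)\le2p^{\lfloor j/2\rfloor}$.
So the multiplicative function $\varrho$ with these values, supported on integers prime to $S_0$, satisfies
\[
\sum_{j\ge0}\frac{\varrho(p^j)}{p^j}\le1+\frac2p+O(p^{-2}),\qquad\sum_{p^j\le y}\varrho(p^j)\log p^j\ll y .
\]
Using $\log K\le\log k+K/k$, we obtain
\[
\log K\sum_{k\le K}\varrho(k)\ll K\sum_{k\le K}\frac{\varrho(k)}k\ll K(\log2K)^2 .
\]
For $v\in S_0$, compactness and \eqref{normal} give $\rho_v(k)\ll k^{1/2}$.
The first assertion follows.

Now let $F(u)\ne0$ and $\Delta_v=|F(u)|_v/\|u\|_v^d$, so that $\prod_v\Delta_v^{-1}\le H(u)^4$.
For $p\notin S_0$ put $n=v_p(F(u))$.
We claim that
\begin{equation}\label{reflect}
j>n/2,\quad\rho_p(p^j)\ne0\quad\Longrightarrow\quad j\le n,\quad\rho_p(p^j)\le\rho_p(p^{n-j}).
\end{equation}
If the fibre is reduced, then $\rho_p(p^j)$ counts the points with $v_p(b_0)\ge j$.
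These valuations have sum at most $n$, which gives the claim.

At a double point, translate $t$ so that $0$ is a common root modulo $p^j$.
Put $b=\min(v_p(a_1),v_p(b_1))$.
The resultant and the inequality $n<2j$ show that
\[
j>n-j\ge v_p(b_1)+b\ge2b .
\]
Any common root modulo $p^j$ has $v_p(t)\ge j-v_p(b_1)>b$.
One of the two congruences then gives $v_p(t)\ge j-b$.
Hence $\rho_p(p^j)\le p^b$.
Conversely, every $t$ with $v_p(t)\ge n-j-b$ is a common root modulo $p^{n-j}$, so $\rho_p(p^{n-j})\ge p^b$.
This proves \eqref{reflect}.

Choose the $k_p$, for $p\notin S_0$, independently with probabilities proportional to $\rho_p(k_p)$.
By \eqref{reflect}, the variable $\log(k_p^2\Delta_p)$ takes a value $y>0$ with at most the probability of $-y$.
Conditioning on the absolute values and comparing with fair signs, we find that $\prod_{p\notin S_0}k_p^2\Delta_p\le1$ with probability at least $1/2$.
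It remains to show, for $v\in S_0$ and a large constant $M$, that
\begin{equation}\label{bad}
\sum_k\rho_v(k)\ll\sum_{k^2\Delta_v\le M}\rho_v(k).
\end{equation}

Cover $\Sigma(\Q_v)$ by finitely many charts, each relatively compact in a chart where \eqref{normal} holds.
Let $k^2\Delta_v>M$.
Then $k$ is large, so the set $\{\ell\mid\sigma_v(u,\ell)\le1/k\}$ is covered by the charts.
In a chart that meets this set, translate one of its points to $t=0$.
Put $\beta=1$ in the linear case and $\beta=\max(|a_1|_v,|b_1|_v)$ in the quadratic case.
The chart contributes $O(1/\beta)$ to $\rho_v(k)$.

The resultant gives $\Delta_v\ll k^{-2}+\beta^2/k$, and hence $M/k<k\Delta_v\ll\beta^2\ll1$.
Choose $k^*\in\Gamma_v$ with $k^*\asymp1/(k\Delta_v)$.
We have $\sigma_v\ll1/k+\beta|t|_v+|t|_v^2$.
So $\sigma_v\le1/k^*$ for $|t|_v\le c/(k^*\beta)$, where $c>0$ is a small constant.
Thus $\rho_v(k^*)\gg1/\beta$.
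This also holds if $k^*=1$, since then $\beta\asymp1$.
Therefore $\rho_v(k)\ll\rho_v(k^*)$.
Finally $k^{*2}\Delta_v\le M$, and each $k^*$ arises from $O(1)$ values of $k$.
This proves \eqref{bad}.
\end{proof}

Let $n(g,r)$ be the number of non-special rational $u$ with $H_g(u)\le r$.
Let $\lambda^\circ(g)$ be the minimum of $1$ and the heights $H_g(u)$ of non-special $u$.
We claim that
\begin{equation}\label{ncirc}
n(g,r)\ll r^4+\frac{r^3}{\lambda}+\frac{r^2}{\lambda\lambda^\circ}.
\end{equation}
We may assume that $n(g,r)>0$, so that $r\ge\lambda^\circ$.
Only the second term of \eqref{minima} needs attention.
Let $w_1,w_2\in M_g$ realize the first two minima.
If $F$ does not vanish on their span, then one of the vectors $w_2+jw_1$ with $0\le j\le4$ is not special, so $\lambda^\circ\le5\lambda_2$.
Otherwise $r\ge\lambda_3$, and $r^2/(\lambda_1\lambda_2)\ll r^3/\lambda_1$.
This proves \eqref{ncirc}.

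We set $\Psi^\circ=\lambda^{-1}(\lambda^\circ)^{-6/5}$.

\begin{lem}\label{tail}
For $K\ge1$ and $t>0$, we have
\[
\nu\{|\fb|\le K,\ \lambda(\fb)\le t\}\ll t^2K^2\log2K,\qquad\int_{|\fb|\le K}\Psi^\circ\,\d\nu\ll K^2(\log2K)^{4/5}.
\]
\end{lem}
\begin{proof}
Fix $Y\ge3$.
Let $A$ be the least number $\ge\log Y$ such that
\[
\sum_{H(u)\le T,\ F(u)\ne0}\rho(u,\infty)\le AT^4\qquad\text{for all }T\le Y .
\]
It is finite by Lemma \ref{hyperbola}.
We first prove both estimates for $K\ll Y^2$ with $A$ in place of $\log2K$.
We then deduce that $A\ll\log Y$.

Suppose that $|\fb|\le K$ and $H_\fb(u)\le t$.
Decrease each $k_v$ as little as possible, to $k_v/n_v$ say, so that the resulting ball $\fb'$ meets $u$.
Put $n=\prod_vn_v$.
Then $|\fb'|\le K/n$, and \eqref{unorm} gives $H(u)\ll tK^{1/2}/n$.
For fixed $(n_v)$, the passage from $\fb'$ to $\fb$ multiplies measures by $O(n^{1+\eps})$.
For $t$ below a small constant, the non-special $u$ therefore account for measure
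\[
\ll\sum_{(n_v)}n^{1+\eps}A\,(tK^{1/2}/n)^4\ll At^4K^2 .
\]
By Lemma \ref{special}(i) and Lemma \ref{hyperbola}, the special $u$ account for measure
\[
\ll\sum_{(n_v)}n^{1+\eps}\,\frac{t^2K}{n^2}\cdot\frac Kn\log2K\ll At^2K^2 .
\]
For larger $t$ we use \eqref{mass}.
So, among the balls of norm at most $K$,
\[
\nu\{\lambda^\circ\le t\}\ll K^2\min(1,At^4),\qquad\nu\{\lambda\le t\}\ll K^2\min(1,At^2).
\]
It follows that $\int(\lambda^\circ)^{-3}\d\nu\ll K^2A^{3/4}$ and $\int\lambda^{-5/3}\d\nu\ll K^2A^{5/6}$.
H\"older's inequality gives $\int\Psi^\circ\d\nu\ll K^2A^{4/5}$.

If $\fb$ meets $u$, then $H_\fb(u)\asymp H(u)|\fb|^{-1/2}$.
Lemma \ref{hyperbola} and \eqref{ncirc} now give, for $T\le Y$,
\begin{align*}
\sum_{H(u)\le T,\ F(u)\ne0}\rho(u,\infty)&\ll\sum_{K=2^j\ll T^2}\int_{K/2<|\fb|\le K}n\big(\fb,O(TK^{-1/2})\big)\,\d\nu\\
&\ll\sum_{K=2^j\ll T^2}\big(T^4+T^3K^{1/2}A^{4/5}\big)\ll T^4(\log Y+A^{4/5}).
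\end{align*}
Thus $A\ll\log Y+A^{4/5}$, and so $A\ll\log Y$.
We conclude by taking $Y=3K^{1/2}$.
\end{proof}

\subsection{Proof of Lemma \ref{upper}}

Let $x$ be one of the points to be counted.
The balls $\fb$ adapted to $x$ have measure $\gg1$ and norm $\asymp K$.
They satisfy $H_\fb(x)\ll R$ by \eqref{shrink}.
If $Q$ is not split, Lemma \ref{point} and \eqref{mass} give the bound $O(K^2R^3)$.

Let $Q$ be split.
Choose a rational line $\Lambda_u\ni x$ with $H(u)\ll H(x)^{1/2}$.
By Lemma \ref{special}(ii), there are $O(K^2R^2\log2R)$ points $x$ for which $u$ is special.
For the others, we note that $\sigma_v(u,\ell_v)\ll\dist_v(x,\ell_v)$, so \eqref{unorm} gives $H_\fb(u)\ll R^{1/2}$.
By \eqref{line} and \eqref{ncirc}, a given ball is adapted to
\[
\ll\sum_{\lambda^\circ\le r=2^j\ll R^{1/2}}\frac{R^2}{r^2}\,n(\fb,r)\ll R^3+\frac{R^{5/2}}\lambda+\frac{R^2\log(2R/\lambda^\circ)}{\lambda\lambda^\circ}\ll R^3+R^{5/2}\Psi^\circ(\fb)
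\]
such points.
We integrate over $|\fb|\ll K$ and apply Lemma \ref{tail}.
\qed

\subsection{Proof of Lemma \ref{cusp}}

Let $Q$ be split.
By \eqref{unorm} we have $\lambda(\fb)\gg K^{-1/2}$, so Lemma \ref{tail} gives $\int\Psi\,\d\nu\ll K^2(\log2K)^3$.
If $m(\fb)<1/Z$, then $\lambda(\fb)\ll Z^{-1/2}$, and the second assertion also follows from Lemma \ref{tail}.

Let $Q$ be non-split.
The first assertion is then \eqref{mass}.
For the second, we may assume that $Z$ is large.
Let $\fb$ be simple and $H_\fb(x)<1/Z$.
Write $|\fb|=k_1k_2k_3$, according as the ratio in \eqref{norm} equals $1/p$, $1$ or $p$.
Then $\ell_p\equiv x$ for $p\mid k_1$, $(x,\ell_p)\equiv0$ for $p\mid k_2$, and
\[
H(x)<k_1/(k_3Z).
\]

In the cone case we have $H_\fb(w)\ll1$, so \eqref{sep} forces $x=w$.
The number of balls is then $\ll\sum_{k_1>Z}(K/k_1)^2\ll K^2/Z$.

Otherwise, restrict each $k_i$ to a range $(K_i/2,K_i]$ and put $Y=2K_1/(K_3Z)\le K_1$.
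Given $x$ and the $k_i$, there are $O(K^\eps K_3)$ balls.
The points $x\in C(\Q)$ give $O(YK_1)$ pairs $(x,k_1)$.
If $x\notin C$, then $k_1$ divides all $f_i(x)$, so it takes $O(K^\eps)$ values.
Moreover $e(x)\ge k_1\ge H(x)$, whence $H_X(x)\le Y^2$.
There are $O(Y^{2+\eps})$ such points in $U$ by \eqref{apriori}, whose proof used only Lemma \ref{upper}.

The same bound holds for the points on $D$.
For 2-23 and 2-26, the surface $\pi(D)$ is an irreducible quadric.
For 2-21, we have $D(\Q)=\emptyset$, since the fibre of $X\to Q'$ through a rational point of $D$ would map to a rational line on $Q$.
Altogether the number of balls in the given ranges is
\[
\ll K^\eps\,YK_1\,K_2K_3^2\ll K^\eps K_1^2K_2K_3/Z\ll K^{2+\eps}/Z .
\]
There are $O((\log2K)^3)$ dyadic ranges, and the lemma follows.
\qed

\subsection{Proof of Lemma \ref{count}}

We use the following case of Birch's theorem \cite[Theorem 1]{Birch}.
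Fix a non-degenerate integral quadratic form in five variables.
Let $\mathcal R\subset[-1,1]^5$ be a box with sides parallel to the axes and of length at most one.
The number of integral zeros in $P\mathcal R$ is $\mathfrak S\,\mathfrak J(\mathcal R)P^3+O(P^{3-\theta_0})$.
Here $\mathfrak S$ is the singular series, $\mathfrak J$ is the Leray measure on the real cone, and $\theta_0>0$ and the implied constant do not depend on $\mathcal R$.

For an adelic point $y$ of the punctured cone over $Q$, put $\Phi(y)=\phi(y)$ if $\prod_v\|y_v\|_v^3\le Te_S(y)$, and $\Phi(y)=0$ otherwise.
Here $\phi$ is extended by zero along $C$.
Since $\fb$ is trivial on $S$, our sum is $\sum_x\Phi(\fb x)$.

By reduction theory \cite{Godement}, we can write $\fb=\omega a\gamma$.
Here $\gamma\in G(\Q)$, the element $\omega$ lies in a fixed compact subset of $G(\A)$, and $a$ is a real point of a fixed maximal $\Q$-split torus.
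The non-trivial weights of this torus on $\Q^5$ occur in inverse pairs, and their weight spaces are rational isotropic lines.
Hence $m(\fb)\ge1/Z$ implies that $a$ and $a^{-1}$ have entries $O(Z)$.
Our sum equals $\sum_x\Phi(\omega ax)$.

Represent $x$ by primitive vectors in $\Z^5$.
The finite places enter $\Phi(\omega ax)$ only through the class of $x$ in $\bP^4(\Z/M)$, where $M$ depends only on $z$ and $\phi$.
The class of $y$ consists of those primitive vectors of $\Z^5$ that lie in $\Z y+M\Z^5$.
We remove the primitivity by M\"obius inversion over a common divisor $n$.
This leaves sums of weights $\psi(x/P)$, with $P=T^{1/3}/n$, over the non-zero zeros of $q$ in finitely many fixed lattices.

On the real cone, $\psi$ is a Lipschitz function of the direction, multiplied by the indicator function of a star-shaped set with a Lipschitz radial function.
The Lipschitz constants, the radial function and its inverse are $O_{z,\phi}(Z^{O(1)})$.
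We cut the support into boxes of side $\xi$ and apply Birch's theorem to each of them.
The error is
\[
\ll_{z,\phi}Z^{O(1)}\big(\xi P^3+\xi^{-5}P^{3-\theta_0}\big).
\]
We take $\xi=P^{-\theta_0/6}$ and sum over $n\le T^{1/3}$.
The remaining $n$ contribute $O_{z,\phi}(Z^{O(1)}T^{1/3})$ trivially.
Thus our sum is $c(\fb)T+O_{z,\phi}(Z^{c_0}T^{1-\theta})$, where $c(\fb)$ is independent of $T$.

To identify $c(\fb)$, we fix $\fb$ and let $T\to\infty$.
The rational points of $Q$ are equidistributed with respect to the Tamagawa measure of any adelic metric, with $\alpha(Q)=1/3$ \cite[\S5]{Peyre}.
We use the metric that defines $H_\fb^3$.
Since $-K_Q\cong\cO(3)$ equivariantly, its Tamagawa measure is the translate of $\tau_Q$ by $\fb^{-1}$.
This translation does not change $\phi\,e_S$.
Hence $c(\fb)=\frac13\int\phi\,e_S\,\d\tau_Q$.
\qed

\end{document}
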